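\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\newtheorem{defi}[equation]{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Bif}{Bif}

\begin{document}

\title{A local analytic form of the Dynamical Andr\'e-Oort Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bifurcation locus, Mandelbrot set, unlikely intersections}
\subjclass[2020]{Primary 37F46; Secondary 37P45, 32U40}

\begin{abstract}
We prove a local analytic form of the Dynamical Andr\'e-Oort Conjecture for polynomials, in all degrees and dimensions. If the postcritically finite maps in a germ of complex manifold accumulate on an open piece of the support of its bifurcation measure, then the germ is algebraic and is defined by critical orbit relations. The main step is to show that an arbitrarily small piece of the bifurcation locus of a critical point, taken only as a set, determines the family up to semiconjugacy. In particular, no bifurcation locus of a one-parameter family of polynomials is locally conformally equivalent to a Julia set.
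\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The Dynamical Andr\'e-Oort Conjecture of Baker and DeMarco \cite{BD}, recently proved by Ji and Xie \cite{JX3}, describes the algebraic families of rational maps in which the \emph{postcritically finite (PCF)} maps, those whose critical orbits are all finite, are Zariski dense. We show that for polynomials the phenomenon is local, and that algebraicity can be moved from the hypothesis to the conclusion.

Let $\cP_d\cong\C^{d-1}$ be the space of monic centered polynomials of degree $d\ge2$ with numbered critical points, and let $L$ be the Lyapunov exponent of the measure of maximal entropy. A locally closed complex submanifold $V\subset\cP_d$ of dimension $r$ carries the \emph{bifurcation measure} $\mu_V=(dd^cL|_V)^r$. The following result is proved in Section~\ref{proof section}.

\begin{thm}
\label{main}
Let $V\subset\cP_d$ be a connected, locally closed complex submanifold of dimension $r\ge1$. If the closure of the set of PCF maps in $V$ contains a nonempty relatively open subset of $\supp\mu_V$, then $V$ lies in a special algebraic subvariety of dimension $r$. Conversely, if $V$ lies in such a subvariety, then this closure contains all of $\supp\mu_V$.
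\end{thm}

We now define special subvarieties. A \emph{pair} $(f,a)$ over a connected complex manifold $\Lambda$ is a holomorphic family of monic polynomials $f_t$ of degree at least $2$, together with a holomorphic function $a\colon\Lambda\to\C$, the \emph{marked point}. We call $a$ \emph{critical} if $f_t'(a(t))=0$ for all $t$.

\begin{defi}
Let $(f,a)$ and $(g,b)$ be pairs over $\Lambda$. We call $t\in\Lambda$ a {\bf related parameter} if there are integers $k,l\ge1$ and $m,n\ge0$, non-constant polynomials $A,B,H$, and $w\in\C$ such that
\begin{equation}
\label{relation}
f_t^k\circ A=A\circ H,\quad g_t^l\circ B=B\circ H,\quad f_t^m(a(t))=A(w),\quad g_t^n(b(t))=B(w).
\end{equation}
The pairs are {\bf related} if this holds for all $t$ outside a proper analytic subset, with one and the same type $(k,l,m,n,\deg A,\deg B)$.

An irreducible subvariety of $\cP_d$ of dimension $r$ is {\bf special} if there are $r$ critical points such that, over its smooth locus, every other critical point is persistently preperiodic or related to one of them.
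\end{defi}

Theorem~\ref{main} rests on a rigidity property of generalized Mandelbrot sets. For a pair $(f,a)$, let $M_a$ be the set of $t$ for which the orbit of $a(t)$ under $f_t$ is bounded. Its boundary $\partial M_a$ is the \emph{bifurcation locus} of the pair. For $f_t(z)=z^d+t$ and $a=0$, the set $M_a$ is the multibrot set $\M_d$.

\begin{thm}
\label{rigid}
Let $(f,a)$ and $(g,b)$ be pairs of arbitrary degrees over a connected complex manifold, with $a$ critical. If there is an open set $U$ such that
$$U\cap\partial M_a=U\cap\partial M_b\neq\emptyset,$$
then $(f,a)$ and $(g,b)$ are related.
\end{thm}

Some hypothesis on $a$ is needed: take $f_t=g_t=z^2$ and $a(t)=t$, and let $b$ be a general M\"obius map preserving the unit disk. Writing $\Bif(f)=\supp dd^cL(f_t)$ for the full bifurcation locus of a family, we deduce the following in Section~\ref{symmetries}.

\begin{cor}
\label{consequences}
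\begin{itemize}
\item[(a)] Let $f$ be a one-parameter holomorphic family of polynomials. Let $J$ be the Julia set of a rational map of degree at least $2$, or the limit set of a non-elementary Kleinian group. There is no conformal map $\varphi$ on an open set $U$ with $\varphi(U\cap\Bif(f))=\varphi(U)\cap J\ne\emptyset$.
\item[(b)] If $\varphi$ is conformal on a domain $U$ and $\varphi(U\cap\partial\M_d)=\varphi(U)\cap\partial\M_d\neq\emptyset$, then $\varphi(t)=\zeta t$ with $\zeta^{d-1}=1$. The same holds for every polynomial $\varphi$ with $\varphi(\M_d)=\M_d$.
\item[(c)] Let $\Bif$ be the bifurcation locus of the space of all monic centered polynomials of degree $d$. Every biholomorphism $\varphi\colon U\to U'$ between domains of this space with $\varphi(U\cap\Bif)=U'\cap\Bif\neq\emptyset$ is conjugation by a $(d-1)$-st root of unity.
\end{itemize}
\end{cor}

Ghioca, Krieger and Nguyen \cite{GKN} obtained a case of the Dynamical Andr\'e-Oort Conjecture by proving that $\M_d$ is not a filled Julia set. Part (a) extends their theorem to small pieces of all polynomial bifurcation loci, and part (b) answers their Question~4.2. For the quadratic Mandelbrot set both statements are due to Luo \cite{Luo}. Gauthier and Vigny \cite{GV} proved that the support of the bifurcation measure of cubic polynomials is not the Julia set of a regular polynomial endomorphism of $\C^2$.

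We recall what is known for algebraic families. Baker and DeMarco \cite{BD} treated polynomials parametrized by the affine line. There the bifurcation measure is the harmonic measure of $M_a$, so it is determined by the whole set $M_a$. Plane curves of unicritical parameters were handled in \cite{GKNY}, all curves of polynomials by Favre and Gauthier \cite{FG}, and rational maps by Ji and Xie \cite{JX2,JX3}. These proofs use arithmetic equidistribution to obtain an identity between measures. The preprint \cite{Can} likewise derives a dynamical relation from the proportionality of bifurcation currents, or of their products. Our hypotheses concern only supports, and only in a small open set.

If PCF maps are Zariski dense in an irreducible subvariety of $\cP_d$, then they accumulate on the support of its nonzero bifurcation measure, by the equidistribution theorem of Yuan and Zhang \cite[\S6.3]{YZ}. So Theorem~\ref{main} also gives a new proof of the algebraic conjecture for polynomials. For analytic families it is not enough to ask for infinitely many PCF maps, since a transcendental curve can be interpolated through infinitely many of them.

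The difficulty in Theorem~\ref{rigid} is that very little is known about the topology of $M_a$. It may fail to be locally connected, and its interior may have non-hyperbolic components. A priori $b$ could even escape where $a$ is bounded. In Section~\ref{limb section} we show that $M_a$ nevertheless has, everywhere along its boundary, small pieces attached to the rest at no more than one point. On these pieces the Green functions of $a$ and $b$ are comparable, and a rescaling argument then produces the relation. To pass to Theorem~\ref{main}, we apply Theorem~\ref{rigid} to the leaves of $r$ laminations by transcendental curves.

Several ingredients come from earlier work. Harmonic measures were compared under local symmetries of locally connected or disconnected Julia sets in \cite{Luo,DFG}. Rescaling at parameters where critical points land on repelling cycles goes back to Tan Lei \cite{Tan} and to Buff and Epstein \cite{BE}. The laminar currents we use were introduced by Dujardin \cite{Du}. Levin's finiteness theorem was applied to sequences of rescalings in \cite{LP,JX1}. Our method depends on the basin of infinity and does not cover rational maps (see Question~\ref{question}).

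\section{Proof of Theorem~\ref{main}}
\label{proof section}

Here we derive Theorem~\ref{main} from Theorem~\ref{rigid}, a theorem of Dujardin, and Proposition~\ref{box}, whose proof is postponed to Section~\ref{limb section}.

For a polynomial $P$ of degree $d$, let $K_P$ be its filled Julia set and $J_P$ its Julia set. Let $G_P=\lim d^{-n}\log^+|P^n|$ and $\mu_P=dd^cG_P$. Then
$$L(P)=\int\log|P'|\,d\mu_P=\log d+\sum_{P'(c)=0}G_P(c).$$
For a pair $(f,a)$ put $G_a(t)=G_{f_t}(a(t))$ and $T_a=dd^cG_a$. The function $G_a$ is continuous and plurisubharmonic, it vanishes exactly on $M_a$, and it is pluriharmonic elsewhere. Hence $\supp T_a=\partial M_a$; moreover $T_a\wedge T_a=0$ (see \cite{DF}). We often use the fact that products of currents with continuous potentials give no mass to proper analytic subsets \cite{BT}.

\begin{lemma}
\label{countable}
Let $(f,a)$ and $(g,b)$ be pairs over $\Lambda$ of degrees $d$ and $e$. Let $Z$ be the Zariski closure of the set of quadruples $(f_t,a(t),g_t,b(t))$.
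\begin{itemize}
\item[(i)] If the pairs are not related, then the related parameters lie in a countable union of proper analytic subsets of $\Lambda$.
\item[(ii)] If they are related, then \eqref{relation} is solvable, with a fixed type, on a dense Zariski open subset of $Z$. There is $\kappa>0$ such that $G_Q(y)=\kappa G_P(x)$ and $L(P)/\log d=L(Q)/\log e$ for all $(P,x,Q,y)\in Z$.
\item[(iii)] At a related parameter, $a$ is preperiodic if and only if $b$ is.
\end{itemize}
\end{lemma}

\begin{proof}
The variety $Z$ is irreducible. For each type, the subset of $Z$ on which \eqref{relation} is solvable is constructible, by Chevalley's theorem. So it lies in a proper subvariety or contains a dense Zariski open set. This gives (i) and the first claim of (ii).

If $P^k\circ A=A\circ H$, then $G_P\circ A=(\deg A)G_H$, and so $A_*\mu_H=\mu_P$. The chain rule and the invariance of $\mu_H$ then give $L(H)=kL(P)$. The same applies to $Q$, and $d^k=\deg H=e^l$. This proves the two identities on a dense subset of $Z$, hence everywhere by continuity. Finally, since $A$ and $B$ are finite-to-one, each condition in (iii) says that $w$ is preperiodic for $H$.
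\end{proof}

\begin{lemma}
\label{passive}
Let $(f,a)$ be a pair with $a$ not persistently preperiodic, and let $W\subset M_a$ be a domain. Then $a(t)$ does not land on a repelling cycle for any $t\in W$. If it lands on an attracting cycle of period $N$ for some $t_0\in W$, then $f_t^{Nk}(a(t))$ converges locally uniformly on $W$ to an attracting fixed point $p(t)$ of $f_t^N$.
\end{lemma}

\begin{proof}
The functions $f_t^n(a(t))$ are locally uniformly bounded on $W$, hence equicontinuous. If $a$ landed on a repelling cycle at one parameter, then at all nearby parameters its orbit would stay close to that cycle from the same time on, and so would lie on it. Thus $a$ would be persistently preperiodic.

In the attracting case the sequence converges near $t_0$, hence on $W$ by Vitali's theorem. An orbit converging to a repelling point lands on it, so $|(f_t^N)'(p(t))|\le1$ on $W$. The inequality is strict by the maximum principle.
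\end{proof}

Marked critical points $c_1,\dots,c_k$ \emph{fall transversely} at $t_0$ if there are integers $m_i$ and holomorphically moving repelling periodic points $p_i(t)$ such that the functions $f_t^{m_i}(c_i(t))-p_i(t)$ vanish at $t_0$ with independent differentials. The following is \cite[Corollary~0.2]{Du}; one inclusion is due to Buff and Epstein \cite{BE}.

\begin{thm}[Dujardin]
\label{dujardin}
In any holomorphic family, the support of $T_{c_1}\wedge\dots\wedge T_{c_k}$ is the closure of the set of parameters at which $c_1,\dots,c_k$ fall transversely.
\end{thm}

Suppose that $\dim\Lambda=r$ and that $c_2,\dots,c_r$ fall transversely all along a smooth curve $\ell$, with fixed $m_i$ and $p_i$. Let $c$ be any marked critical point. Applying Theorem~\ref{dujardin} first on $\ell$ and then on $\Lambda$, we get
\begin{equation}
\label{slice}
\supp dd^c(G_c|_\ell)\subset\supp\,(T_c\wedge T_{c_2}\wedge\dots\wedge T_{c_r}).
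\end{equation}

The next notion is the basic tool of the paper.

\begin{defi}
Let $(f,a)$ be a pair over a disk $\Lambda$. A {\bf limb} of $M_a$ is a Jordan domain $\Omega\Subset\Lambda$ which meets $M_a$ and whose boundary contains at most one point of $M_a$.
\end{defi}

A limb also meets the complement of $M_a$, so it meets $\partial M_a$.

\begin{lemma}
\label{dichotomy}
Let $\Omega$ be a limb of $M_a$. Then $\Omega\setminus M_a$ is connected. If $(g,b)$ is a pair with $\partial M_a\subset M_b$ and $\partial M_b\subset M_a$, then either $\Omega\subset M_b$ or $\Omega\cap M_a=\Omega\cap M_b$.
\end{lemma}

\begin{proof}
The set $\Gamma=\partial\Omega\setminus M_a$ is connected. Each of its points has a neighborhood which avoids $M_a$ and meets $\Omega$ in a connected set. So only one component of $\Omega\setminus M_a$ has boundary points on $\Gamma$. Any other component would have its whole boundary in $M_a$, contradicting the maximum principle for $G_a$.

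Since $\Gamma$ avoids $\partial M_b$, it is contained in $M_b$ or disjoint from it. In the first case $G_b=0$ on $\partial\Omega$, hence on $\Omega$. In the second case $\partial\Omega\setminus M_b=\Gamma$, so $\Omega\setminus M_b$ is connected by the same argument. The connected sets $\Omega\setminus M_a$ and $\Omega\setminus M_b$ intersect near $\Gamma$. The first avoids $\partial M_b$ and the second avoids $\partial M_a$, so each contains the other.
\end{proof}

A \emph{horseshoe} for $f$ over a domain $\Delta\subset\Lambda$ consists of a round disk $E\subset\C$ and two inverse branches $h_{t,0},h_{t,1}$ of an iterate $f_t^q$. We require them to be holomorphic on $\Delta\times E$, with images in two disjoint compact subsets of $E$ that do not depend on $t$. For $\omega\in\{0,1\}^\N$ put
$$k_t(\omega)=\lim_{n\to\infty}h_{t,\omega_1}\circ\dots\circ h_{t,\omega_n}.$$
This point is holomorphic in $t$. The map $k_t$ is a homeomorphism onto an expanding Cantor subset of $J_{f_t}$, and it conjugates the shift to $f_t^q$. Let $\nu$ be the $(\frac12,\frac12)$ Bernoulli measure. The \emph{potential} of the horseshoe is
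$$u_t(z)=\int\log|z-k_t(\omega)|\,d\nu(\omega).$$
It is continuous in $(t,z)$, because $(k_t)_*\nu$ gives mass $O(\rho^\alpha)$ to disks of radius $\rho$, for some $\alpha>0$ and locally uniformly in $t$.

\begin{prop}
\label{box}
Let $f$ be a family over a manifold of dimension $r$, with marked critical points $c_1,\dots,c_r$. Let $U$ be an open set meeting $\supp(T_{c_1}\wedge\dots\wedge T_{c_r})$. Then there are a domain $\Delta\subset U$, integers $n_i$, bounded Jordan domains $D_i$, and horseshoes over $\Delta$ with disks $E_i\Subset D_i$, codings $k^i$ and potentials $u^i$, with the following properties.
\begin{itemize}
\item[(a)] The functions $z_i=f_t^{n_i}(c_i(t))$ map $\Delta$ biholomorphically onto $D_1\times\dots\times D_r$.
\item[(b)] If $\ell\subset\Delta$ is a holomorphic graph over $D_i$, then $M_{c_i}\cap\ell$ has a limb in $\ell$ which contains $\ell\cap\{z_i\in E_i\}$.
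\item[(c)] Let $u(t)=\sum_iu^i_t(z_i(t))$ and $E=E_1\times\dots\times E_r\subset\Delta$. There is a point $x\in E$ at which $c_1,\dots,c_r$ fall transversely and $u(x)<\min_{\partial E}u$.
\end{itemize}
\end{prop}

We will repeatedly use the following standard fact. A holomorphic map from a product of bounded Jordan domains into a compact subset of that product has a unique fixed point, which is attracting. The fixed point varies continuously, or holomorphically, when the map does.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $U\subset V$ be open, with $U\cap\supp\mu_V$ nonempty and contained in the closure of the PCF maps. All critical orbits are bounded on $U\cap\supp\mu_V$. Since $\mu_V=(\sum_cT_c)^r$, we may number the critical points so that $T_{c_1}\wedge\dots\wedge T_{c_r}\ne0$ on $U$. We apply Proposition~\ref{box} and keep its notation. Let $b$ be a critical point which is related to none of $c_1,\dots,c_r$. We will show that $b$ is persistently preperiodic.

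\emph{Step 1: the leaves.} Fix $i$, and fix sequences $\omega^j\in\{0,1\}^\N$ for $j\ne i$. For each value of $z_i$, the equations
$$z_j(t)=k_t^j(\omega^j)\qquad(j\neq i)$$
are a fixed point problem of the above kind. So they define a holomorphic graph $\ell$ over $D_i$, along which their differentials are independent. We call $\ell$ an \emph{$i$-leaf}; it depends continuously on the $\omega^j$. When $r=1$, the only leaf is $\Delta$. We claim that on every $i$-leaf
\begin{equation}
\label{mutual}
G_b\,dd^c(G_{c_i}|_\ell)=G_{c_i}\,dd^c(G_b|_\ell)=0.
\end{equation}
If the $\omega^j$ are periodic, then the $c_j$ with $j\ne i$ fall transversely along $\ell$. By \eqref{slice}, both Laplacians are then supported in $U\cap\supp\mu_V$, where $G_b=G_{c_i}=0$. The general case follows by approximation, because $G_b|_\ell$ and $G_{c_i}|_\ell$, viewed as functions on $D_i$, converge locally uniformly.

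By \eqref{mutual}, Lemma~\ref{dichotomy} applies to the limb given by Proposition~\ref{box}(b). Together with Theorem~\ref{rigid}, it shows that \emph{on each $i$-leaf $\ell$, either $G_b=0$ on $\ell\cap E$, or $b$ and $c_i$ are related over $\ell$.}

\emph{Step 2: $G_b$ vanishes near $x$.} The current $dd^c\,u^j_t(z_j(t))$ is the $\nu$-average of the currents of integration on the pairwise disjoint hypersurfaces $z_j=k_t^j(\omega)$. Laminar currents with bounded potentials intersect leaf by leaf \cite[Theorem~3.1]{Du}. Hence on $E$ we have
$$m:=T_b\wedge(dd^cu)^{r-1}=(r-1)!\sum_{i=1}^r\int_{i\text{-leaves}}dd^c(G_b|_\ell)\,d\nu^{\otimes(r-1)}(\ell).$$
By Lemma~\ref{countable}(i), the related parameters for $b$ and some $c_i$ lie in a countable union $Y$ of proper analytic subsets. By Step 1, a leaf which contributes to $m$ lies in $Y$ up to a countable set. Since $dd^c(G_b|_\ell)$ has no atoms, $m$ is carried by $Y$. But $m$ gives no mass to analytic sets, so $m=0$.

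Choose $\beta$ and $\varepsilon>0$ such that $v=\beta+\varepsilon\sum|z_i|^2$ satisfies $v(x)>u(x)$ and $v<u$ on $\partial E$. Then $\max(u,v)$ equals $u$ near $\partial E$, so Stokes' theorem gives
$$\int_ET_b\wedge(dd^c\max(u,v))^{r-1}=m(E)=0.$$
Near $x$ we have $\max(u,v)=v$, which is strictly plurisubharmonic, and so $T_b=0$ there. By Theorem~\ref{dujardin}, $x\in\supp\mu_V$, and therefore $G_b(x)=0$. Being nonnegative and pluriharmonic, $G_b$ vanishes on a ball $W\subset U$ around $x$.

\emph{Step 3: $b$ is persistently preperiodic.} Suppose it is not. The ball $W$ contains a PCF map, and every cycle of such a map is repelling or superattracting. By Lemma~\ref{passive}, there is $N$ such that $f_t^{Nk}(b(t))$ converges on $W$ to an attracting fixed point $p(t)$ of $f_t^N$.

The local degree of $f_t^N$ at $p(t)$ is constant outside a proper analytic subset of $W$. Choose $x'\in W\cap\supp\mu_V$ outside this subset. For $t$ near $x'$, a small disk of fixed radius around $p(t)$ is mapped into itself by $f_t^N$ and contains no preimage of $p(t)$ other than $p(t)$. For a fixed large $k$, this disk contains $f_t^{Nk}(b(t))$. So every PCF parameter near $x'$ satisfies $f_t^{Nk}(b(t))=p(t)$. This equation defines a proper analytic subset which contains $\supp\mu_V$ near $x'$, a contradiction.

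\emph{Step 4: algebraicity.} Let $X$ be the Zariski closure of $V$. By the above and Lemma~\ref{countable}(ii), each critical point is persistently preperiodic on $X$ or related over $X$ to one of $c_1,\dots,c_r$. In particular all critical orbits are bounded at any point of $X$ where those of $c_1,\dots,c_r$ are.

Consider the $r$ polynomial equations which express the preperiodicity of $c_1,\dots,c_r$ at $x$. They cut out a nonempty algebraic subset of $X$ contained in the connectedness locus. This locus is compact \cite{BH}, so the subset is finite. Hence $\dim X=r$, and $X$ is special.

For the converse, Lemma~\ref{countable}(ii) shows that $\mu_V$ is a multiple of $T_{c_1}\wedge\dots\wedge T_{c_r}$, and that the relations hold outside a proper analytic subset $Y$ of $V$. Since $\mu_V(Y)=0$, Theorem~\ref{dujardin} shows that the parameters outside $Y$ at which $c_1,\dots,c_r$ fall transversely are dense in $\supp\mu_V$. They are PCF by Lemma~\ref{countable}(iii).
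\end{proof}

\section{A piece of the bifurcation locus determines the family}
\label{limb section}

We now prove Proposition~\ref{box} and Theorem~\ref{rigid}. We need some classical facts about the external rays of a monic polynomial $P$ with $K_P$ connected.
\begin{itemize}
\item[(R1)] Every periodic ray lands at a repelling or parabolic periodic point. All periodic rays landing on a given cycle have the same period. A periodic ray landing at a multiple fixed point is fixed \cite[\S18]{Milnor}.
\item[(R2)] The fixed rays, together with their landing points, cut the plane into open regions each containing at most one fixed point \cite[Theorem~3.3]{GM}.
\item[(R3)] Suppose that a ray of rational angle lands at a point whose orbit avoids the critical points and ends on a repelling cycle. Then for all monic $Q$ near $P$, the ray of the same angle is smooth and lands at the continuation of that point. The closed ray, parametrized by potential, depends continuously on $Q$, and each of its points depends holomorphically on $Q$ \cite[Appendix~B]{GM}, \cite[Expos\'e VIII]{DH}.
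\end{itemize}

\begin{defi}
A {\bf stable loop} for a monic polynomial $P$ is a continuous family of Jordan curves $\gamma_Q\colon S^1\to\C$, defined for all monic $Q$ near $P$, with the following properties: each $\gamma_Q(s)$ is holomorphic in $Q$; we have $\gamma_Q(s)\notin K_Q$ for $s\ne1$; and $\gamma_P$ surrounds a point of $J_P$.
\end{defi}

The next lemma is the essential use of the hypothesis that $a$ is critical.

\begin{lemma}
\label{loops}
Let $(f,a)$ be a pair of degree $d$ over a disk $\Lambda$, with $a$ critical and $\partial M_a\ne\emptyset$. Then for some $t_1\in\partial M_a$, the polynomial $f_{t_1}$ has three stable loops bounding pairwise disjoint closed Jordan domains.
\end{lemma}

\begin{proof}
If $K_{f_t}$ is disconnected for some $t\in\partial M_a$, we take three components of a regular level set $\{G_{f_t}=\varepsilon\}$ with $\varepsilon$ small, and keep them fixed as the polynomial varies. So we assume that $K_{f_t}$ is connected for all $t\in\partial M_a$. We are free to replace $\Lambda$ by any smaller disk meeting $\partial M_a$. This set has no isolated points, so we can avoid any given discrete set in doing so.

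\emph{Step 1: parabolic points.} Let $\Sigma$ be the countable set of $t$ such that, for some $n$, the number of distinct roots of $f_t^n(z)-z$ is smaller than its maximum over $\Lambda$. For each $n$, the number of multiple roots is the same for all $t\notin\Sigma$. Fix one parameter outside $\Sigma$, and choose $n_0$ such that its finitely many parabolic points are all multiple fixed points of $f^{n_0}$. For each multiple $n$ of $n_0$, the maps $f_t^n$ and $f_t^{n_0}$ have equally many multiple fixed points at this parameter, and hence at every $t\notin\Sigma$. Therefore, for $t\notin\Sigma$, every parabolic point of $f_t$ is a multiple fixed point of $f_t^{n_0}$. This remains true when $n_0$ is replaced by a multiple.

\emph{Step 2: a long non-repelling cycle.} Shrink $\Lambda$ so that $f_t^n(a(t))\ne a(t)$ for all $t$ and all $1\le n\le d^{n_0}$, and so that $a(t)$ has a holomorphic preimage $a^*(t)$. Note that $a^*(t)\neq a(t)$. The sequence $f_t^n(a(t))$ is not normal, so by Montel's theorem it cannot avoid both $a$ and $a^*$. Thus at some parameter $a$ is periodic, with exact period $N>d^{n_0}$. Since $a$ is critical, this cycle is attracting, and the parameter lies in a component $W$ of the interior of $M_a$. By Lemma~\ref{passive}, the cycle persists and stays attracting throughout $W$.

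The set $\Lambda\cap\partial W$ is contained in $\partial M_a$ and disconnects $\Lambda$, so it is uncountable. Choose $t_1$ in it with $t_1\notin\Sigma$. Distinct roots of $f_t^N(z)-z$ do not collide as $t\to t_1$. Hence $f_{t_1}$ has a non-repelling cycle of exact period $N$. It is not parabolic, because $N>n_0$.

\emph{Step 3: a pair of rays.} By (R1), no periodic ray lands on this cycle. By (R2), the closed rays fixed by $f_{t_1}^N$ therefore cut the plane into at least $N$ regions. Fewer than $d^{n_0}$ rays have period dividing $n_0$, and a ray which lands alone does not separate the plane. So two rays of period not dividing $n_0$ land at a common point. This point is repelling, by Step 1 and (R1).

By (R3), this configuration persists near $t_1$. We shrink $\Lambda$ accordingly, replace $n_0$ by a multiple which is divisible by the period of these rays, and repeat Steps 2 and 3. After $d$ rounds we reach $t_1\in\partial M_a$ such that $P=f_{t_1}$ has a non-repelling periodic point $p$ at which no periodic ray lands, and $d$ such pairs of rays with distinct periods. These pairs land on $d$ distinct repelling cycles. As $P$ has at most $d-1$ critical points, one of the landing points, say $y$, lies in no critical orbit.

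\emph{Step 4: three sectors.} Let $R$ be the line formed by $y$ and its two rays. Let $F$ be an iterate of $P$ which fixes both rays and $p$. Let $S_n$ be the component of $\C\setminus F^{-n}(R)$ which contains $p$. These domains are simply connected and decreasing, and $F\colon S_{n+1}\to S_n$ is proper.

This map has degree at least $2$. Otherwise its inverse would be a self-map of $S_n$ fixing $p$, with derivative of modulus at least $1$. By the Schwarz lemma, $F|_{S_n}$ would be conjugate to a rotation, which is impossible since $S_n$ contains escaping points.

The line $R$ contains no critical value of $F^2$. So $F^{-2}(R)$ is a disjoint union of lines, each made of two rays and their common landing point. Since $F^2\colon S_2\to S_0$ has degree at least $4$, at least four of these lines bound $S_2$. The complementary regions and the lines form the vertices and the edges of a finite tree. This tree has a vertex of valence at least $4$, so it has at least three ends. We get three regions with disjoint closures, each bounded by a single line.

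Each side of $R$ contains points of $J_P$, for instance the landing points of periodic rays of other periods. Hence so does each of the three regions. Truncate them along the equipotential $G_P=1$. By (R3), the resulting boundaries are stable loops.
\end{proof}

To transfer these loops to parameter space we use Ahlfors' islands theorem (see \cite{Berg}): given three bounded Jordan domains with disjoint closures, a transcendental entire function maps some domain conformally onto one of them.

\begin{proof}[Proof of Proposition~\ref{box}]
Let $S=\supp(T_{c_1}\wedge\dots\wedge T_{c_r})$. By Theorem~\ref{dujardin}, the $c_i$ fall transversely at some point of $U$. Through this point passes a small holomorphic disk in $U$ along which $c_2,\dots,c_r$ keep falling transversely, and in which $c_1$ has nonempty bifurcation locus. By \eqref{slice}, this locus is contained in $S$. Lemma~\ref{loops} thus gives $t_1\in S\cap U$ and three stable loops $\gamma^1,\gamma^2,\gamma^3$ for $f_{t_1}$.

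Choose bounded Jordan domains $D^j\Subset\widetilde D^j$, with the closures of the $\widetilde D^j$ disjoint, such that $D^j$ contains $\gamma^j_{t_1}$. Every open set meeting a Julia set contains a horseshoe, obtained from a homoclinic orbit of a repelling point outside the critical orbits. Choose one with disk $E^j$ compactly contained in the interior of $\gamma^j_{t_1}$. Let $N\subset U$ be a small ball around $t_1$, over which these horseshoes persist and each $\gamma^j_t$ stays in a fixed compact subset of $D^j\setminus\overline{E^j}$.

The potential $u^j_{t_1}$ is harmonic outside the Cantor set and tends to $+\infty$ at infinity. So it attains its minimum $\beta^j$ only on the Cantor set. Thus $u^j_{t_1}\ge\beta^j+3r\delta$ on $\partial E^j$ for some $\delta>0$ and all $j$. Since periodic sequences are dense, after shrinking $N$ we can find periodic sequences $\omega^j$ such that, for all $t\in N$,
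\begin{equation}
\label{margin}
u_t^j(k_t^j(\omega^j))<\beta^j+\delta,\qquad |u^j_t-u^j_{t_1}|<\delta\ \text{ on }\overline{E^j}.
\end{equation}

(a) Choose $t_0\in N$ at which the $c_i$ fall transversely, onto points $p_i(t)$ fixed by some iterate $f_t^\pi$ with multipliers $\lambda_i(t)$. Let $\phi_{i,t}$ be the Poincar\'e function, defined by
$$f_t^\pi(\phi_{i,t}(w))=\phi_{i,t}(\lambda_i(t)w),\qquad\phi_{i,t}(0)=p_i(t),\qquad\phi_{i,t}'(0)=1.$$
Write $f_t^{m_i}(c_i(t))=\phi_{i,t}(x_i(t))$ with $x_i(t_0)=0$. By transversality, the $x_i$ are local coordinates. Substitute $x_i=\lambda_i(t_0)^{-n}w_i$. For bounded $w$, the parameter $t$ tends to $t_0$ exponentially fast in $n$, so $(\lambda_i(t)/\lambda_i(t_0))^n\to1$. Hence
$$f_t^{m_i+\pi n}(c_i(t))\longrightarrow\phi_{i,t_0}(w_i)$$
locally uniformly on $\C^r$. Each $\phi_{i,t_0}$ maps some domain conformally onto some $\widetilde D^{j(i)}$. So for large $n$, the functions on the left map a domain $\Delta\subset N$ biholomorphically onto $\prod_iD^{j(i)}$. From now on the index $i$ refers to the domain, loop and horseshoe numbered $j(i)$.

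(b) Let $t(z)$ be the point of $\ell$ above $z\in D_i$. For $s\in S^1$, let $\Gamma(s)$ be the fixed point of the self-map $z\mapsto\gamma^i_{t(z)}(s)$ of $D_i$. The map $\Gamma$ is continuous, and it is injective because each $\gamma^i_t$ is. For $s\neq1$, the critical point $c_i$ escapes at the parameter $t(\Gamma(s))$. Contracting the closed path $t(\Gamma(s))$ to $t_1$ inside $N$ deforms $\Gamma$ into $\gamma^i_{t_1}$ without meeting $\overline{E_i}$. So $\Gamma$ surrounds $E_i$. Finally, $E_i$ contains the fixed point of $z\mapsto k^i_{t(z)}(\omega^i)$, at which $c_i$ has bounded orbit. Thus $\Gamma$ bounds the required limb.

(c) Let $x$ be the fixed point of $t\mapsto(k^i_t(\omega^i))_i$, in the coordinates of (a). It is attracting and the $\omega^i$ are periodic, so the $c_i$ fall transversely at $x$. By \eqref{margin}, we have $u(x)<\sum\beta^i+r\delta$, whereas $u\ge\sum\beta^i+2r\delta$ on $\partial E$.
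\end{proof}

Taking $r=1$, we see that \emph{in a one-parameter family with $a$ critical, every open set meeting $\partial M_a$ contains the closure of a limb.} This lets us pass from sets to Green functions.

\begin{lemma}
\label{comparable}
Let $(f,a)$ and $(g,b)$ be pairs over a disk, with $a$ critical. Suppose that $M_a=M_b=:M$ and $\partial M\ne\emptyset$. Then there are a limb $\Omega'$ and a constant $C$ such that $C^{-1}G_a\le G_b\le CG_a$ on $\Omega'$.
\end{lemma}

\begin{proof}
Both functions vanish on $M$ and are harmonic elsewhere. By the maximum principle, it suffices to find a limb on whose boundary the inequalities hold. If some limb has boundary disjoint from $M$, this follows from compactness. Assume that no limb does.

Choose limbs $\Omega'\Subset\Omega$, and write $\partial\Omega\cap M=\{y\}$ and $\partial\Omega'\cap M=\{y'\}$. The set $\Omega\setminus M$ is connected by Lemma~\ref{dichotomy}. It is simply connected, since by our assumption no Jordan curve in it surrounds a point of $M$. Let $\psi\colon\mathbb D\to\Omega\setminus M$ be a Riemann map. The free boundary arc $\partial\Omega\setminus\{y\}$ corresponds to an open arc $I\subset S^1$, and $\psi$ has asymptotic value $y$ at the ends of $I$.

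At the points of $S^1\setminus\overline I$, all cluster values of $\psi$ lie in $M$. So the positive harmonic functions $G_a\circ\psi$ and $G_b\circ\psi$ tend to $0$ there. They extend by reflection, with nonzero normal derivatives. Hence their quotient extends continuously and positively to $S^1\setminus\overline I$.

Now consider the open arc $\partial\Omega'\setminus\{y'\}\subset\Omega\setminus M$. A curve ending at a boundary point pulls back under $\psi$ to a curve ending on $S^1$, and distinct endpoints give distinct endpoints \cite[Proposition~2.14]{Pom}. Since $y'\notin\partial\Omega$, the pullback of our arc ends, in both directions, at points of $S^1\setminus\overline I$. So $G_b/G_a$ is bounded above and below on the arc.
\end{proof}

A polynomial is \emph{exceptional} if it is conjugate to a power map or, up to sign, to a Chebyshev polynomial. Exceptional polynomials are PCF, and by a theorem of Fatou they are the only polynomials whose Julia set contains a relatively open smooth arc. We need two results about the others. The first is \cite[Theorem~1]{Levin}, in the form given in \cite[Theorem~3.1]{JX1}; the second is a case of \cite[Theorem~1.7]{JX1}.

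\begin{thm}[Levin, Ji--Xie]
\label{julia}
Let $P$ be a non-exceptional polynomial and let $D$ be a disk meeting $J_P$.
\begin{itemize}
\item[(i)] If univalent maps $\sigma_n\colon D\to\C$ satisfy $\sigma_n^{-1}(J_P)=J_P\cap D$ and converge to the identity, then $\sigma_n$ is the identity for large $n$.
\item[(ii)] Let $Q$ be a polynomial of degree at least $2$, and let $\sigma\colon D\to\C$ be univalent with $\sigma^{-1}(J_Q)=J_P\cap D$. If $\sigma^*\mu_Q$ and $\mu_P$ have the same null sets in $D$, then the graph of $\sigma$ lies in an irreducible algebraic curve which is preperiodic under $(P^k,Q^l)$ for some $k,l\ge1$.
\end{itemize}
\end{thm}

We also need the following description of invariant curves, due to Medvedev and Scanlon \cite{MS}. If $P$ is non-exceptional, an irreducible curve which is invariant under $(P^k,Q^l)$, and is neither horizontal nor vertical, has the form
\begin{equation}
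\label{curve}
\{(A(w),B(w)):w\in\C\},\qquad P^k\circ A=A\circ H,\quad Q^l\circ B=B\circ H,
\end{equation}
with non-constant polynomials $A,B,H$. Indeed, the smooth projective model of the curve carries a self-map $H$ of degree at least $2$, and the poles of the coordinate functions $A,B$ form a finite totally invariant set. So the model is $\mathbb P^1$, and there are at most two poles. If there were two, $J_P$ would be the image of a circle under $A$ and $P$ would be exceptional. We place the only pole at $\infty$.

\begin{prop}
\label{rescale}
Let $(f,a)$ and $(g,b)$ be pairs of degrees $d$ and $e$ over a Riemann surface, with $a$ critical. If $C^{-1}G_a\le G_b\le CG_a$ on an open set meeting $\partial M_a$, then the pairs are related.
\end{prop}

\begin{proof}
Apply Proposition~\ref{box} in this open set, with $r=1$. We use $z_1$ as the parameter, so that $f_t^{n_1}(a(t))=t$, and we drop the index from the horseshoe. For $\omega\in\{0,1\}^\N$ let $t_\omega$ be the solution of $t=k_t(\omega)$. Distinct sequences give distinct parameters.

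There are uncountably many $\omega$ whose orbit closure under the shift contains no periodic sequence, for example the Sturmian sequences. By Lemma~\ref{countable}(i), it is enough to show that $t_\omega$ is a related parameter for each such $\omega$. Fix one, and put $P=f_{t_\omega}$ and $Q=g_{t_\omega}$. The critical point $a(t_\omega)$ has infinite orbit, so $P$ is not exceptional.

\emph{Step 1: rescaling.} For $z\in E$ and $n\ge1$, let $\eta_n(z)$ be the unique solution $t$ of
$$t=h_{t,\omega_1}\circ\dots\circ h_{t,\omega_n}(z).$$
Then $\eta_n$ is holomorphic, $f_t^{qn}(t)=z$ at $t=\eta_n(z)$, and $\eta_n\to t_\omega$ uniformly. Choose $m_n$ with $e^{m_n}\le d^{qn}<e^{m_n+1}$, and put
$$\sigma_n(z)=g_t^{m_n}(b(t)),\qquad t=\eta_n(z).$$
After enlarging $C$, the hypothesis gives $C^{-1}G_{f_t}(z)\le G_{g_t}(\sigma_n(z))\le CG_{f_t}(z)$ at $t=\eta_n(z)$. So the $\sigma_n$ are uniformly bounded, and all their limits lie in
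$$\cS=\{\sigma\colon E\to\C\text{ holomorphic}:\ C^{-1}G_P\le G_Q\circ\sigma\le CG_P\}.$$

The set $\cS$ is compact. Its members are non-constant and satisfy $\sigma^{-1}(K_Q)=K_P\cap E$, hence also $\sigma^{-1}(J_Q)=J_P\cap E$. If $\tau_j\to\sigma$ in $\cS$, then Theorem~\ref{julia}(i) applies to $\sigma^{-1}\circ\tau_j$ near a point of $J_P$ where $\sigma'\ne0$, and shows that $\tau_j=\sigma$ for large $j$. Thus $\cS$ is finite. Choose $s_n\in\cS$ with $\sigma_n-s_n\to0$ locally uniformly.

If $t=\eta_{n+1}(z)$, then $t=\eta_n(h_{t,\omega_{n+1}}(z))$ by uniqueness. Hence
$$\sigma_{n+1}(z)=g_t^{j_n}\bigl(\sigma_n(h_{t,\omega_{n+1}}(z))\bigr),$$
where the integers $j_n=m_{n+1}-m_n$ are bounded. So the functions $s_{n+1}-Q^{j_n}\circ s_n\circ h_{t_\omega,\omega_{n+1}}$ tend to $0$. They range over a finite set, so they vanish for large $n$. Writing $x_n=P^{qn}(t_\omega)$, we obtain
\begin{equation}
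\label{exact}
s_{n+1}\circ P^q=Q^{j_n}\circ s_n\quad\text{near $x_n$, for all large $n$.}
\end{equation}

\emph{Step 2: $|s_n'(x_n)|$ is bounded away from $0$ for large $n$.} Otherwise, along a subsequence, $s_n'(x_n)\to0$ and $x_n\to x$. By \eqref{exact} and the chain rule, $s_{n+i}'(x_{n+i})\to0$ along the same subsequence, for every fixed $i\ge0$. Hence each point $P^{qi}(x)$ is a critical point of some member of $\cS$. There are finitely many such points on the Cantor set, so $x$ is preperiodic. Then the orbit closure of $\omega$ contains a periodic sequence, contrary to our choice.

\emph{Step 3: the orbit of $b$ lies on the graphs.} Put $y_n=Q^{m_n}(b(t_\omega))$. Since $\eta_n(x_n)=t_\omega$, we have $y_n=\sigma_n(x_n)$. Hence $\varepsilon_n=|y_n-s_n(x_n)|$ tends to $0$. The map $P^q$ is uniformly expanding on the Cantor set. So by \eqref{exact} and Step 2, there is $i$ such that, for all large $n$, the derivative of $Q^{m_{n+i}-m_n}$ at $s_n(x_n)$ has modulus at least $3$. Only finitely many iterates of $Q$ occur here, so $\varepsilon_{n+i}\ge2\varepsilon_n$ for large $n$. This forces $\varepsilon_n=0$ for large $n$.

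Fix such an $n$. The functions $CG_P-G_Q\circ s_n$ and $G_Q\circ s_n-C^{-1}G_P$ are continuous and nonnegative, vanish on $K_P$, and are harmonic off $K_P$. So they are subharmonic, and $C^{-1}\mu_P\le s_n^*\mu_Q\le C\mu_P$ on $E$. By Theorem~\ref{julia}(ii), the graph of $s_n$ near $x_n$ lies in a preperiodic curve, which contains $(x_n,y_n)$. Some forward image of this curve is periodic, hence of the form \eqref{curve} for suitable $k$ and $l$. This is \eqref{relation} at $t_\omega$.
\end{proof}

In one variable we obtain a little more than Theorem~\ref{rigid}.

\begin{thm}
\label{rigid 2}
Let $(f,a)$ and $(g,b)$ be pairs over a Riemann surface, with $a$ critical. If an open set $U$ satisfies $\emptyset\ne U\cap\partial M_a\subset\partial M_b$ and $U\cap\partial M_b\subset M_a$, then the pairs are related.
\end{thm}

\begin{proof}
Take a limb $\Omega$ of $M_a$ in a disk contained in $U$. It meets $\partial M_b$, so it is not contained in $M_b$. By Lemma~\ref{dichotomy}, $\Omega\cap M_a=\Omega\cap M_b$. Now apply Lemma~\ref{comparable} over $\Omega$, and then Proposition~\ref{rescale}.
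\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By Theorem~\ref{rigid 2}, we may assume that the parameter space has dimension at least $2$. Choose a product $N\times D\subset U$, with $D$ a disk, whose central slice meets both $M_a$ and its complement. Then $G_a$ is not harmonic on this slice. After shrinking $N$, it is harmonic on no slice $\{s\}\times D$.

Let $O\subset N\times D$ be open. The slice of $\overline O$ over $s$ equals the closure of the slice of $O$, unless $s$ lies on the boundary of the projection of $O\cap(N\times D')$ for some $D'$ in a countable basis of $D$. These boundaries are nowhere dense. We apply this to the complements of $M_a$ and $M_b$. For $s$ outside a meager set, the two pairs restricted to $\{s\}\times D$ then have the same nonempty bifurcation locus, so they are related over this slice. By the Kuratowski--Ulam theorem, the set of related parameters is not meager. Lemma~\ref{countable}(i) finishes the proof.
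\end{proof}

\section{Unlikely conformal relations between bifurcation loci}
\label{symmetries}

It remains to prove Corollary~\ref{consequences}. We start with a reduction. Let $U$ be an open set meeting $\Bif(f)$. The set $U\cap\Bif(f)$ lies in no proper analytic subset, so after shrinking $U$ we may mark all the critical points, and conjugate the family to a monic one. Then $\Bif(f)$ is the union of the finitely many closed sets $\partial M_c$, and one of them has nonempty relative interior. Shrinking $U$ again, we may assume that
\begin{equation}
\label{single}
U\cap\Bif(f)=U\cap\partial M_a\ne\emptyset\quad\text{for one marked critical point $a$.}
\end{equation}

\begin{proof}[Proof of Corollary~\ref{consequences}(a)]
Suppose that $\varphi$ exists, and assume \eqref{single}. Repelling periodic points, or loxodromic fixed points, are dense in $J$. Transporting a contracting germ by $\varphi^{-1}$, we find a disk $\Delta\subset U$ around a point $t_0\in\partial M_a$ and a univalent map $\tau\colon\Delta\to\Delta$, such that $\tau^n\to t_0$ and $\tau^{-1}(\partial M_a)=\Delta\cap\partial M_a$. By Theorem~\ref{rigid}, the pairs $(f_t,a(t))$ and $(f_{\tau(t)},a(\tau(t)))$ are related. By Lemma~\ref{countable}(ii), $L(f_{\tau(t)})=L(f_t)$. Iterating, we find that $L(f_t)=L(f_{t_0})$ on $\Delta$, which contradicts $t_0\in\Bif(f)$.
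\end{proof}

\begin{proof}[Proof of Corollary~\ref{consequences}(b)]
Suppose that $\tau$ is univalent on a domain meeting $\partial\M_d$, and that the pairs $(z^d+t,0)$ and $(z^d+\tau(t),0)$ are related. By Lemma~\ref{countable}(ii), the two Green functions are proportional on the Zariski closure of the graph of $\tau$. So this closure is an irreducible curve. It is neither horizontal nor vertical, and by Lemma~\ref{countable}(iii) it contains infinitely many points with both coordinates PCF. By \cite[Theorem~1.1]{GKNY}, the only such curves are the lines $y=\zeta x$ with $\zeta^{d-1}=1$. In view of Theorem~\ref{rigid}, this proves the first statement.

Now let $\varphi$ be a polynomial with $\varphi(\M_d)=\M_d$. Take a disk $U$ which meets $\partial\M_d$ and contains no critical value of $\varphi$. Each point of $U\cap\partial\M_d$ is sent into $\M_d$ by one of the finitely many inverse branches of $\varphi$. After shrinking $U$, a single branch $\tau$ serves for all of these points. Put $M_a=U\cap\M_d$ and $M_b=\tau^{-1}(\M_d)$. Taking boundaries in $U$, we have $\partial M_a\subset M_b\subset M_a$. Hence $\partial M_a\subset\partial M_b\subset M_a$, and Theorem~\ref{rigid 2} applies. By the first paragraph $\tau$ is multiplication by a $(d-1)$-st root of unity, and therefore so is $\varphi$.
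\end{proof}

For part (c) we use Engstrom's theorem \cite{Eng}. If non-constant polynomials satisfy $P\circ X=A\circ Y$, then $P$ and $A$ have a common left compositional factor of degree $\gcd(\deg P,\deg A)$. If moreover $\deg P=\deg A$, then $Y=\lambda\circ X$ and $P=A\circ\lambda$ for an affine map $\lambda$.

\begin{lemma}
\label{generic}
Let $P$ have degree $d\ge3$ and $d-1$ distinct critical points, with infinite and pairwise disjoint orbits. If $P^k\circ A=A\circ H$ with $A$ and $H$ non-constant polynomials, then $H$ is affinely conjugate to $P^k$.
\end{lemma}

\begin{proof}
The critical points of $P$ are simple and have distinct images. Hence $P$ is indecomposable, and an affine map $\lambda$ with $P\circ\lambda=P$ fixes every critical point, so it is the identity. We argue by induction on $\deg A$, the case $\deg A=1$ being clear.

If $\gcd(d,\deg A)>1$, then Engstrom's theorem gives $A=P\circ A_1$. Thus $P\circ P^k\circ A_1=P\circ A_1\circ H$, and a second application gives $P^k\circ A_1=A_1\circ H$. The induction hypothesis applies.

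Suppose that $\deg A>1$ is coprime to $d$. For every multiple $n$ of $k$, the curve $P^n(x)=A(y)$ is irreducible, because the degrees are coprime. So it is the image of $w\mapsto(A(w),H^{n/k}(w))$. Let $y$ be a critical point of $A$, and let $x$ be a simple root of $P^n(x)=A(y)$. Choose $w$ above $(x,y)$. Differentiating $P^n\circ A=A\circ H^{n/k}$ at $w$ gives $A'(w)=0$. So there are fewer than $\deg A$ simple roots. On the other hand, $A(y)$ occurs at most once in the critical orbits of $P$. Hence there are at least $d^n-2d^{n-1}$ simple roots, a contradiction for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{consequences}(c)]
The case $d=2$ is contained in (b), so let $d\ge3$. We apply the reduction \eqref{single} to the families $P$ and $\varphi(P)$ in turn. By Theorem~\ref{rigid}, the resulting pairs are related over a subdomain of $U$.

Choose $P$ in this subdomain, outside a suitable countable union of proper analytic subsets. Then $P$ is a related parameter, both $P$ and $\varphi(P)$ satisfy the hypothesis of Lemma~\ref{generic}, and $J_P$ has no nontrivial affine symmetry. The degrees are equal, so $k=l$ in \eqref{relation}. By Lemma~\ref{generic}, some affine conjugate $Q$ of $\varphi(P)$ satisfies $Q^k=P^k$. Engstrom's theorem gives $Q=\lambda\circ P$ with $\lambda$ affine. Since $J_Q=J_P$, the map $\lambda$ preserves $J_P$, and so $Q=P$.

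Thus $\varphi(P)(z)=\zeta^{-1}P(\zeta z)$ for some $(d-1)$-st root of unity $\zeta$. One value of $\zeta$ serves on a non-meager set, and hence on all of $U$.
\end{proof}

Our construction of limbs uses external rays, and we do not know a substitute for them outside the polynomial setting.

\begin{question}
\label{question}
Do Theorems~\ref{main} and~\ref{rigid} hold for rational maps, with relations defined by invariant algebraic curves?
\end{question}

A positive answer for Theorem~\ref{rigid} would settle the question of DeMarco, Wang and Ye \cite[Question~2.4]{DWY}, who ask whether the two critical points on the curves $\mathrm{Per}_1(\lambda)$ of quadratic rational maps always have distinct bifurcation loci.

\end{document}
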